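\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\PHom}{\mathcal{PH}om}
\newcommand{\pdeg}{\operatorname{pdeg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\dbar}{\bar\partial}

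\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The Quantum Horn Problem in the Hyperfinite Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the possible spectral distributions of unitaries $u_1,\ldots,u_m$ in the hyperfinite $\mathrm{II}_1$ factor with $u_1\cdots u_m=1$. They are precisely the limits of those allowed for matrices by the quantum Horn inequalities. In particular, every such limit is attained by an exact solution in every $\mathrm{II}_1$ factor. The proof constructs stable parabolic bundles glued along trees, bounds their Donaldson functionals independently of the rank using the arithmetic Bogomolov inequality, and minimizes the limiting functional inside an injective von Neumann algebra.
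\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background: From unitary matrices to finite factors}

Given $m\geq3$ conjugacy classes in $\mathrm U(n)$, when do they contain matrices with product $1$? This is known as the unitary, or quantum, Horn problem. A solution is a unitary local system on the sphere with $m$ punctures, and the theorem of Mehta--Seshadri~\cite{MS} translates its existence into that of a semistable parabolic bundle. In this way Agnihotri--Woodward~\cite{AW} and Belkale~\cite{Belkale} obtained a complete answer in terms of linear inequalities, indexed by Gromov--Witten invariants of Grassmannians.

The problem makes sense in any von Neumann algebra $\cN$ with a faithful normal tracial state $\tau$. The list of eigenvalues of a unitary $u$ is replaced by its \textit{distribution}, the probability measure on the circle with moments $\tau(u^k)$. Let $\cQ_m(\cN)$ be the set of $m$-tuples of distributions of unitaries $u_1,\ldots,u_m\in\cN$ with $u_1\cdots u_m=1$. The matrix case determines the \textit{limiting quantum Horn body}
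\[
\cQ_m\coloneqq\overline{\bigcup_{n\geq1}\cQ_m(M_n(\bC))},
\]
where the closure is taken in the weak topology.

Each point of $\cQ_m$ has approximate solutions in the hyperfinite $\mathrm{II}_1$ factor $R$, and hence an exact solution in an ultrapower $R^\omega$. This argument says nothing about exact solutions in $R$, or in any other separable factor given in advance. The unitary group of such a factor is not compact, and solutions in matrix algebras of growing size have no reason to converge.

\subsection{Goals}

Our goal is to remove the ultrapower.

\begin{theorem}\label{thm:main}
Let $\nu_1,\ldots,\nu_m$, $m\geq3$, be probability measures on the unit circle. The following are equivalent:
\begin{enumerate}[(1)]
\item $(\nu_1,\ldots,\nu_m)\in\cQ_m$.
\item There are unitaries $u_i\in R$ with distributions $\nu_i$ and $u_1\cdots u_m=1$.
\item Such unitaries exist in every $\mathrm{II}_1$ factor.
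\item Such unitaries exist in $R^\omega$.
\end{enumerate}
\end{theorem}

The content is the implication (1)$\implies$(2). The measures are arbitrary, and no strictness of the quantum Horn inequalities is assumed. The theorem computes $\cQ_m(\cN)$ for every $\mathrm{II}_1$ factor $\cN$ which embeds in $R^\omega$. For other factors it gives the inclusion $\cQ_m\subseteq\cQ_m(\cN)$. We prescribe distributions throughout, not unitary orbits, which are finer invariants in a $\mathrm{II}_1$ factor.

\subsection{Related Work}

Horn-type problems in finite factors were studied by Bercovici and Li~\cite{BL}, who described the distributions of sums of self-adjoint elements of $R^\omega$. Bercovici, Collins, Dykema, Li, and Timotin~\cite{BCDLT} proved that the additive Horn inequalities are necessary in every finite factor, and singular numbers of products were treated in~\cite{BCDL}. The existence statements in this line of work come from matrix approximation. A similar gap between approximate and exact solutions appears in the Schur--Horn and carpenter problems, see~\cite{DFHS}.

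The closest published existence theorem in $R$ that we know of is Ozawa's, in the appendix to~\cite{MR}. It realizes in $R$ the families of projections with scalar sum found by Kruglyak, Rabanovich, and Samo\u{\i}lenko. To our knowledge, exact solvability of the unitary problem in $R$ has remained open, even for $m=3$.

Several ideas in the proof have well-known precursors. We use wall-crossing for parabolic bundles as in Boden--Hu~\cite{BH} and Thaddeus~\cite{Thaddeus}, together with Ringel's device of building tree modules from elementary extension classes~\cite{Ringel}. For stable tree modules of Kronecker quivers, see Weist~\cite{Weist}. The functional that we minimize is Donaldson's~\cite{Donaldson}. The formalism of curvature and moment maps over a $*$-algebra with a trace is developed by Haiden--Katzarkov--Kontsevich--Pandit~\cite[Section 4.4]{HKKP}. The use of integrality to keep a determinant or a potential bounded below goes back at least to L\"uck's approximation theorem~\cite{Lueck}, and it also occurs in operator scaling~\cite{GGOW}. Here that role is played by the arithmetic Bogomolov inequality of Miyaoka, Moriwaki~\cite{Moriwaki}, and Soul\'e~\cite{Soule}.

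\subsection{Contents of the paper}

\subsubsection{Trees}

In Section~\ref{sec:trees} we show that whenever stable parabolic bundles with given generic weights exist, one of them is described by $0/1$-matrices whose off-diagonal entries form a tree (Theorem~\ref{thm:tree}). Such matrices are close to block-diagonal ones, and they define lattices of small height.

\subsubsection{The potential}

Section~\ref{sec:potential} concerns parabolic bundles with coefficients in a tracial von Neumann algebra. We prove that if the Donaldson functional is bounded below, then the required unitaries exist \textit{in the same algebra} (Theorem~\ref{thm:flat}). An exact convexity identity takes the place of compactness.

\subsubsection{Heights and the limit}

Stability gives a lower bound for the functional in each rank, but we need one which survives as the rank tends to infinity. This is obtained in Section~\ref{sec:height} from Arakelov geometry (Theorem~\ref{thm:bound}). In Section~\ref{sec:limit} we combine the three results and give some consequences.

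\subsection{Conventions, notation, and terminology}\label{subsec:conventions}

\begin{itemize}
\item A \textit{tracial von Neumann algebra} comes with a faithful normal tracial state $\tau$, and $\|x\|_p\coloneqq\tau(|x|^p)^{1/p}$. On $M_n(\bC)$ we have $\tau=\frac1n\tr$. The operator norm is $\|x\|_\infty$.
\item We fix $m\geq3$, a prime $p>2m$, and $K\coloneqq\bQ(\zeta)\subset\bC$, where $\zeta$ is a primitive $p$-th root of unity. Our marked points are
\[
z_i\coloneqq1+\zeta+\cdots+\zeta^{i-1},\qquad i=1,\ldots,2m.
\]
Their differences are cyclotomic units, so they define disjoint sections of $\bP^1$ over the ring of integers $\cO_K$. The last $m$ points are auxiliary and will have trivial monodromy.
\item We fix a smooth radial function $\psi\colon\bC\setminus\{0\}\to\mathbb R$ which equals $\log|z|$ near $0$ and vanishes outside a small disc, and put $\psi_i(z)\coloneqq\psi(z-z_i)$. The disc is so small that the supports of the $\psi_i$ are disjoint. We use the same notation, and require the same property, for all other embeddings of $K$ in $\bC$.
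\end{itemize}

\section{Parabolic bundles and trees}\label{sec:trees}

In this section we construct stable parabolic bundles of a special combinatorial form. Section~\ref{subsec:parabolic} recalls standard material, Section~\ref{subsec:presentations} describes bundles and their extensions by constant matrices, and Section~\ref{subsec:wall} contains the construction.

\subsection{Weights and walls}\label{subsec:parabolic}

A \textbf{quasi-parabolic bundle} is a vector bundle $E$ on $\bP^1_\bC$ with complete flags $0=E_{i,0}\subset\cdots\subset E_{i,n}=E|_{z_i}$ for $i=1,\ldots,m$. For rank $n$ and degree $d$, the space of \textbf{weights} is
\[
\cW(n,d)\coloneqq\Big\{\alpha=(\alpha_{ij})\ \Big|\ 1>\alpha_{i1}>\cdots>\alpha_{in}>0,\quad d+\sum_{i,j}\alpha_{ij}=0\Big\},
\]
where $\alpha_{ij}$ is attached to $E_{i,j}/E_{i,j-1}$. A quasi-parabolic bundle with weights is a \textbf{parabolic bundle}.

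The \textbf{type} of a subbundle $F\subset E$ of rank $r$ is the pair $(e,I)$, where $e=\deg F$ and $I=(I_1,\ldots,I_m)$ lists the $r$-element sets of indices $j$ at which $F|_{z_i}\cap E_{i,j}$ jumps. Its parabolic degree is
\begin{equation}\label{eq:pdeg}
\pdeg_\alpha F\coloneqq e+\sum_{i=1}^m\sum_{j\in I_i}\alpha_{ij}.
\end{equation}
The bundle $E$ is \textbf{$\alpha$-stable} (resp.\ \textbf{$\alpha$-semistable}) if this number is negative (resp.\ non-positive) whenever $0<r<n$.

For any integer $e$ and any sets $I_i$ of a common size $0<r<n$, the vanishing of~\eqref{eq:pdeg} defines a \textbf{wall}. Only finitely many walls meet $\cW(n,d)$, and $\alpha$ is \textbf{generic} if it lies on none of them. Two non-constant $0/1$-vectors which are proportional modulo constants are equal or complementary. Thus each wall comes from exactly two types, $(e,I)$ and $(d-e,I^c)$.

We will use the following standard facts.
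\begin{enumerate}[(P1)]
\item If an irreducible tuple $U_1,\ldots,U_m\in\mathrm U(n)$ has product $1$ and eigenvalues $\exp(2\pi\sqrt{-1}\alpha_{ij})$, with $\alpha\in\cW(n,d)$, then an $\alpha$-stable bundle exists~\cite{MS}. See~\cite{Belkale} for genus zero.
\item The stack of quasi-parabolic bundles of rank $n$ and degree $d$ is smooth and irreducible. Stability is an open condition both on the bundle and on the weights. A morphism between stable bundles of parabolic degree zero is zero or an isomorphism.
\item Parabolic extensions of $E''$ by $E'$ are classified by $\Ext^1(E'',E')=H^1(\PHom(E'',E'))$. Here $\PHom$ is the sheaf of homomorphisms which do not decrease weights~\cite{Yokogawa}.
\end{enumerate}

\subsection{Presentations}\label{subsec:presentations}

\begin{definition}
A \textbf{presentation} of rank $n$ consists of matrices $G_1,\ldots,G_{2m}\in\mathrm{GL}_n(\bC)$ and a real number $\lambda_{il}$ for each column $v_{il}$ of $G_i$, such that:
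\begin{enumerate}[(1)]
\item for $i\leq m$, the numbers $\lambda_{i1},\ldots,\lambda_{in}$ are distinct and lie in $(0,1)$,
\item for $i>m$, they lie in $\{-1,0\}$,
\item $\sum_{i,l}\lambda_{il}=0$.
\end{enumerate}
It is a \textbf{tree presentation} if each $G_i-1$ is strictly upper triangular with entries in $\{0,1\}$, these matrices have $n-1$ non-zero entries in total, and the positions of those entries are the edges of a tree on $\{1,\ldots,n\}$.
\end{definition}

Write $V_i^{\geq t}\coloneqq\operatorname{span}\{v_{il}\mid\lambda_{il}\geq t\}\subseteq\bC^n$. A presentation determines two things:
\begin{itemize}
\item A parabolic bundle $E$. As a sheaf, it consists of the sections of $\cO^n$ whose value at $z_i$ lies in $V_i^{\geq0}$ for each $i>m$. Its weighted flag at $z_i$, $i\leq m$, is $V_i^{\geq\bullet}$.
\item Hermitian matrices $a_1,\ldots,a_{2m}$, the \textbf{residues}, where the spectral subspace of $a_i$ for $[t,\infty)$ is $V_i^{\geq t}$. The eigenvalues of $a_i$ are the $\lambda_{il}$.
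\end{itemize}

\begin{lemma}\label{lem:elementary}
Let $E'$ and $E''$ have tree presentations, with disjoint sets of weights at each $z_i$, $i\leq m$. If $\Ext^1(E'',E')\neq0$, then some non-split extension $0\to E'\to E\to E''\to0$ has a tree presentation.
\end{lemma}

\begin{proof}
Let $H\coloneqq\Hom(\bC^{n''},\bC^{n'})$ and $Z\coloneqq z_1+\cdots+z_{2m}$. A local section of $H\otimes\cO$ vanishing along $Z$ is a parabolic homomorphism $E''\to E'$. Thus $H\otimes\cO(-Z)\subseteq\PHom(E'',E')$, with torsion quotient. Since $H^1(\bP^1,\cO)=0$, both maps in
\[
H^{\oplus2m}\longrightarrow H^1(H\otimes\cO(-Z))\longrightarrow\Ext^1(E'',E')
\]
are surjective. The image of $(X_i)_i$ is represented by the \v Cech cocycle which equals $X_i$ on a punctured neighborhood of $z_i$. Up to sign, this is the class of the extension presented by
\[
G_i\coloneqq\begin{pmatrix}1&X_i\\0&1\end{pmatrix}\begin{pmatrix}G_i'&0\\0&G_i''\end{pmatrix}=\begin{pmatrix}G_i'&X_iG_i''\\0&G_i''\end{pmatrix}.
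\]
The class depends linearly on the tuple of blocks $X_iG_i''$, which is arbitrary. It is therefore non-zero for some tuple having one entry equal to $1$ and all others equal to $0$. This entry joins the two trees by an edge.
\end{proof}

\subsection{Wall-crossing}\label{subsec:wall}

\begin{theorem}\label{thm:tree}
Let $\alpha\in\cW(n,d)$ be generic. If an $\alpha$-stable bundle exists, then there is one with a tree presentation.
\end{theorem}

The proof will be given after the following lemma.

\begin{lemma}\label{lem:empty}
If $n\geq2$ and $\cW(n,d)\neq\emptyset$, then there is a non-empty open set of weights in $\cW(n,d)$ for which no semistable bundle exists.
\end{lemma}

\begin{proof}
Put $c\coloneqq-d/(mn)\in(0,1)$. Choose $\gamma$ in the closure of $\cW(n,d)$ with $\gamma_{ij}=c$ for $i\geq2$, and with $\gamma_{11},\ldots,\gamma_{1n}$ distinct and in $(0,1)$.

Any bundle on $\bP^1$ is a sum of line bundles, and its automorphism group acts on the fiber at $z_1$ through a parabolic subgroup. By the Bruhat decomposition we can choose the splitting compatibly with the flag at $z_1$. The numbers $\pdeg_\gamma$ of the summands then add up to zero and are distinct modulo $\bZ$, so one of them is positive. It is at least the smallest positive element of the discrete set $\bigcup_j\big(\gamma_{1j}+(m-1)c+\bZ\big)$, which does not depend on the bundle. Hence every bundle is unstable for all weights sufficiently close to $\gamma$.
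\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
We use induction on $n$. If $n=1$, then $0<-d<m$. We take $G_i=1$ and assign the weight $-1$ to exactly $-d$ auxiliary points. Suppose now that $n\geq2$.

\textbf{Step 1:} \textit{The first wall.}
Choose a line segment $\alpha(t)$, $0\leq t\leq1$, from $\alpha$ to a point of the open set in Lemma~\ref{lem:empty}. Since $\alpha$ is generic, we may assume that no point of the segment lies on two walls. An $\alpha$-stable bundle is unstable at $t=1$, hence strictly semistable at some intermediate time. Let $t_0>0$ be the first time at which \textit{any} bundle of rank $n$ and degree $d$ is strictly semistable, and put $\beta\coloneqq\alpha(t_0)$.

The wall through $\beta$ comes from two complementary types $\mathsf t'$ and $\mathsf t''$. We name them so that~\eqref{eq:pdeg} is negative for $\mathsf t'$ and positive for $\mathsf t''$ when $t<t_0$. Restricting $\beta$ to the two families of index sets gives weights $\beta'$ and $\beta''$ of smaller rank. They are generic, since otherwise $\beta$ would lie on a second wall.

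A strictly $\beta$-semistable bundle has a subbundle and a quotient which are semistable for $\beta'$ and $\beta''$, in some order. By genericity they are stable. By induction there are a $\beta'$-stable bundle $E'$ and a $\beta''$-stable bundle $E''$ with tree presentations.

\textbf{Step 2:} \textit{$\Ext^1(E'',E')\neq0$.}
Consider the smooth stack of pairs $F\subset E$, with $F$ of type $\mathsf t''$, and its forgetful map to the stack of quasi-parabolic bundles. The cokernel of the differential at $F\subset E$ is $\Ext^1(F,E/F)$. If $\Ext^1(E'',E')$ vanished, the map would be smooth at $E''\subset E'\oplus E''$, so its image would contain a non-empty open set. By (P2), some $\alpha$-stable bundle would have a subbundle of type $\mathsf t''$. This is impossible, because that type has positive $\pdeg_\alpha$.

\textbf{Step 3:} \textit{Gluing.}
Let $E$ be the non-split extension of $E''$ by $E'$ given by Lemma~\ref{lem:elementary}. It is $\beta$-semistable. A proper non-zero subbundle $F$ with $\pdeg_\beta F=0$ is semistable of type $\mathsf t'$ or $\mathsf t''$, and thus stable. The map $F\to E''$ cannot be an isomorphism, so it vanishes and $F=E'$. Since $E'$ has negative parabolic degree for $t<t_0$, the bundle $E$ is $\alpha(t)$-stable for $t$ slightly smaller than $t_0$.

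By the choice of $t_0$, it is never strictly semistable on $[0,t_0)$. It is therefore stable on this whole interval. Replacing each $\beta_{ij}$ by $\alpha_{ij}$ in the presentation does not change the flags, and gives the required tree presentation.
\end{proof}

\section{The potential with operator coefficients}\label{sec:potential}

Throughout this section, $\cN$ is a tracial von Neumann algebra and $a=(a_1,\ldots,a_{2m})$ is a tuple of self-adjoint elements of $\cN$. We define the Donaldson functional of $a$ in Section~\ref{subsec:donaldson}. In Section~\ref{subsec:flat} we extract unitaries from a minimizing sequence.

\subsection{The Donaldson functional}\label{subsec:donaldson}

Let $\Omega\coloneqq\bC\setminus\{z_1,\ldots,z_{2m}\}$, with Lebesgue measure. Smoothness of maps $\Omega\to\cN$ refers to the operator norm. We write $\langle x,y\rangle\coloneqq\operatorname{Re}\int_\Omega\tau(x^*y)$, and $\|\cdot\|$ for the norm of $L^2(\Omega;L^2(\cN))$. Also, $\partial\coloneqq\partial/\partial z$ and $\dbar\coloneqq\partial/\partial\bar z$.

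A smooth map $B\colon\Omega\to\cN$ defines the unitary connection $d+B\,d\bar z-B^*dz$. Its curvature is $\mu(B)\,dz\wedge d\bar z$, where
\[
\mu(B)\coloneqq\partial B+\dbar(B^*)+[B,B^*]
\]
is self-adjoint. A smooth map $g$ with invertible values acts by $g\cdot B\coloneqq gBg^{-1}-(\dbar g)g^{-1}$. The infinitesimal action of $\xi$ is $-D_B\xi$, where $D_B\xi\coloneqq\dbar\xi+[B,\xi]$. If $u$ is unitary, then $\mu(u\cdot B)=u\mu(B)u^*$.

Let $\mathfrak p$ be the space of smooth compactly supported maps $\Omega\to\cN$ with self-adjoint values. Integration by parts shows that for any smooth family $B_t$ and any $y\in\mathfrak p$,
\begin{equation}\label{eq:variation}
\frac{d}{dt}\langle y,\mu(B_t)\rangle=-2\langle D_{B_t}y,\dot B_t\rangle.
\end{equation}

\begin{definition}
The \textbf{reference connection} is
\[
B_a\coloneqq\exp\Big(\sum_i\psi_ia_i\Big)\cdot0=-\sum_i(\dbar\psi_i)\,a_i.
\]
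For $x\in\mathfrak p$ let
\[
\varphi(B,x)\coloneqq\int_0^1\langle x,\mu(e^{tx}\cdot B)\rangle\,dt.
\]
The \textbf{potential} of $a$ is the function $S_a(x)\coloneqq\varphi(B_a,x)$ on $\mathfrak p$.
\end{definition}

In polar coordinates at $z_i$, the reference connection equals $d+\sqrt{-1}a_i\,d\theta$ near $z_i$. It is flat there, with clockwise holonomy $\exp(2\pi\sqrt{-1}a_i)$.

Let $\mathcal G$ be the group of smooth maps from $\Omega$ to the invertible elements of $\cN$ which equal $1$ outside a compact set. Put $M(g)\coloneqq S_a\big(\frac12\log(g^*g)\big)$ for $g\in\mathcal G$.

\begin{lemma}\label{lem:cocycle}
For $g\in\mathcal G$ and $x\in\mathfrak p$ we have $M(e^xg)=M(g)+\varphi(g\cdot B_a,x)$.
\end{lemma}

\begin{proof}
We follow the argument of~\cite{Donaldson}. Consider the $1$-form $\langle\dot gg^{-1},\mu(g\cdot B_a)\rangle$ on $\mathcal G$. For a smooth family $g(s,t)$ put $\xi\coloneqq(\partial_tg)g^{-1}$ and $\eta\coloneqq(\partial_sg)g^{-1}$, so that $\partial_s\xi-\partial_t\eta=[\eta,\xi]$. Denote self-adjoint and skew-adjoint parts by the subscripts $+$ and $-$. By~\eqref{eq:variation} and unitary equivariance,
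\[
\langle\xi_+,\partial_s\mu\rangle=2\langle D\xi_+,D\eta_+\rangle+\langle[\xi_+,\eta_-],\mu\rangle,
\]
and similarly with the roles of $s$ and $t$ exchanged. Since $[\eta,\xi]_+=[\eta_+,\xi_-]+[\eta_-,\xi_+]$, it follows that $\partial_s\langle\xi,\mu\rangle=\partial_t\langle\eta,\mu\rangle$. Thus the form is closed.

Its integral along a path $g_t$ does not change if $g_t$ is multiplied on the left by a path of unitaries, so it depends only on $h_t\coloneqq g_t^*g_t$. The positive elements of $\mathcal G$ form a convex set, hence the integral depends only on $h_0$ and $h_1$. It therefore equals $M(g_1)-M(g_0)$. Now take $g_t=e^{tx}g$.
\end{proof}

\begin{lemma}\label{lem:convex}
For any smooth $B$, any $x\in\mathfrak p$, and $|t|\leq1$,
\begin{gather}
\varphi(B,x)-2\varphi(B,x/2)=\tfrac12\|e^x\cdot B-B\|^2,\label{eq:midpoint}\\
\varphi(B,tx)\leq t\langle x,\mu(B)\rangle+t^2e^{4\sup\|x\|_\infty}\|D_Bx\|^2.\label{eq:taylor}
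\end{gather}
\end{lemma}

\begin{proof}
Let $B_t\coloneqq e^{tx}\cdot B$ and $f(t)\coloneqq\varphi(B,tx)$, so $f'(t)=\langle x,\mu(B_t)\rangle$. We have $\dot B_t=-D_{B_t}x$, and thus $\ddot B_t=[x,\dot B_t]$. The operator $T\coloneqq[x,\_\,]$ on $L^2(\Omega;L^2(\cN))$ is bounded and self-adjoint, and $\dot B_t=e^{tT}\dot B_0$. Let $\rho$ be the spectral measure of $T$ at the vector $\dot B_0$. By~\eqref{eq:variation},
\[
f''(t)=2\|\dot B_t\|^2=2\int e^{2t\lambda}\,d\rho(\lambda).
\]
This gives~\eqref{eq:taylor}. Integrating twice, we also find
\[
f(1)-2f(1/2)=\frac12\int\Big(\frac{e^\lambda-1}{\lambda}\Big)^2d\rho(\lambda)=\frac12\Big\|\int_0^1e^{tT}\dot B_0\,dt\Big\|^2,
\]
which is~\eqref{eq:midpoint}.
\end{proof}

\subsection{Flat connections from minimizing sequences}\label{subsec:flat}

\begin{theorem}\label{thm:flat}
If $S_a$ is bounded below, then there are unitaries $u_1,\ldots,u_{2m}\in\cN$ with $u_1\cdots u_{2m}=1$ such that $u_i$ has the same distribution as $\exp(2\pi\sqrt{-1}a_i)$.
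\end{theorem}

We use two estimates for smooth $\cN$-valued unitary connections. For a path $\gamma$ and a closed rectangle $P\subset\Omega$,
\begin{align}
\|\Hol_B(\gamma)-\Hol_{B'}(\gamma)\|_2&\leq2\int_\gamma\|B-B'\|_2\,|dz|,\label{eq:duhamel}\\
\|\Hol_B(\partial P)-1\|_1&\leq2\int_P\|\mu(B)\|_1.\label{eq:stokes}
\end{align}
The first follows from Duhamel's formula. The second follows by differentiating the holonomy along a family of rectangles sweeping out $P$. In both cases the integrand is only multiplied by unitaries, which preserves the norms.

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
\textbf{Step 1:} \textit{Convergence of the connections.}
Choose $g_r\in\mathcal G$, $r\geq1$, with $M(g_r)\leq\inf M+4^{-r}$. The function $M$ is invariant under left multiplication by unitaries. Using polar decompositions, we can thus arrange inductively that $g_{r+1}=e^{x_r}g_r$ with $x_r\in\mathfrak p$. Put $B_r\coloneqq g_r\cdot B_a$. By Lemma~\ref{lem:cocycle} and~\eqref{eq:midpoint},
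\[
\tfrac12\|B_{r+1}-B_r\|^2=M(g_{r+1})+M(g_r)-2M(e^{x_r/2}g_r)\leq2\cdot4^{-r}.
\]
Hence $B_r-B_a$ converges in $L^2(\Omega;L^2(\cN))$. Fix a measurable representative $b$ of the limit and put $B_\infty\coloneqq B_a+b$.

\textbf{Step 2:} \textit{Smooth approximations with small curvature.}
For $y\in\mathfrak p$ we have $\varphi(B_r,ty)\geq-4^{-r}$. Taking $t=\pm2^{-r}$ in~\eqref{eq:taylor} gives
\begin{equation}\label{eq:weak}
|\langle y,\mu(B_r)\rangle|\leq2^{-r}\big(1+e^{4\sup\|y\|_\infty}\|D_{B_r}y\|^2\big).
\end{equation}
Let $\chi_\varepsilon$ be a standard scalar mollifier. Fix a compact subset of $\Omega$ and a sufficiently small $\varepsilon>0$. Apply~\eqref{eq:weak} to $y=\chi_\varepsilon(z-\cdot)\,c$, where $z$ lies in the compact set and $c\in\cN$ is a self-adjoint contraction. Since the $B_r$ are locally bounded in $L^2$, we obtain $\|(\chi_\varepsilon*\mu(B_r))(z)\|_1\to0$ as $r\to\infty$, uniformly in $z$.

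Next, observe that
\[
\mu(\chi_\varepsilon*B_r)=\chi_\varepsilon*\mu(B_r)+[\chi_\varepsilon*B_r,\chi_\varepsilon*B_r^*]-\chi_\varepsilon*[B_r,B_r^*].
\]
Multiplication $L^2\times L^2\to L^1$ is continuous. As $r\to\infty$, the right-hand side therefore tends in $L^1$ on the compact set to
\[
[\chi_\varepsilon*B_\infty,\chi_\varepsilon*B_\infty^*]-\chi_\varepsilon*[B_\infty,B_\infty^*],
\]
and this tends to zero in $L^1$ as $\varepsilon\to0$.

Let $\Omega_j$ be an exhaustion of $\Omega$ by compact sets. Choosing first $\varepsilon$ and then $r$, we find smooth $\cN$-valued maps $C_j$, defined near $\Omega_j$, with
\begin{equation}\label{eq:approx}
\int_{\Omega_j}\big(\|C_j-B_\infty\|_2+\|\mu(C_j)\|_1\big)\leq2^{-j}.
\end{equation}

\textbf{Step 3:} \textit{Monodromy.}
The function $\sum_j1_{\Omega_j}\|C_j-B_\infty\|_2$ is integrable on $\Omega$. Call a horizontal or vertical line \textit{good} if it avoids the $z_i$ and this function is integrable on it. By Fubini's theorem, almost all such lines are good.

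Let $\gamma$ be a path made of finitely many segments of good lines. By~\eqref{eq:duhamel}, the sequence $\Hol_{C_j}(\gamma)$ is Cauchy for $\|\cdot\|_2$. It converges to a unitary $\Hol(\gamma)\in\cN$, and these limits are compatible with concatenation. By~\eqref{eq:stokes} and~\eqref{eq:approx}, $\Hol(\partial P)=1$ for every rectangle $P\subset\Omega$ with sides on good lines.

Consider a finite rectangular grid of good lines which encloses all the $z_i$, with at most one of them in each cell. The grid together with its unpunctured cells is a deformation retract of $\Omega$. Any finite collection of paths as above lies on such a grid. After a choice of base point, $\Hol$ thus defines a representation of $\pi_1(\Omega)$ in the unitary group of $\cN$. We obtain unitaries $u_i$, the holonomies of clockwise generators around the $z_i$, such that $u_\infty\coloneqq u_1\cdots u_{2m}$ is the holonomy of a large clockwise loop.

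\textbf{Step 4:} \textit{Local monodromy.}
Let $Q_\ell$ be the boundary of the square with center $z_i$ and side length $2\ell$. Its sides lie on good lines for almost all $\ell$. For small such $\ell$, the unitary $\Hol(Q_\ell)$ is conjugate to $u_i$. By~\eqref{eq:duhamel} and the Cauchy--Schwarz inequality,
\[
\big\|\Hol(Q_\ell)-\exp(2\pi\sqrt{-1}a_i)\big\|_2^2\leq32\,\ell\int_{Q_\ell}\|b\|_2^2\,|dz|.
\]
The function $\ell\mapsto\int_{Q_\ell}\|b\|_2^2\,|dz|$ is integrable, with integral $\|b\|^2$, whereas $1/\ell$ is not integrable at $0$. The right-hand side therefore tends to zero along a sequence of admissible $\ell\to0$. It follows that $u_i$ and $\exp(2\pi\sqrt{-1}a_i)$ have the same moments.

The reference connection vanishes on large squares, and $1/\ell$ is not integrable at infinity either. The same argument thus gives $\|u_\infty-1\|_2=0$.
\end{proof}

\section{A lower bound from arithmetic surfaces}\label{sec:height}

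In this section $\cN=M_n(\bC)$. Our aim is the following bound, in which the potential is formed with the normalized trace.

\begin{theorem}\label{thm:bound}
There is a constant $C_m$, depending only on $m$, with the following property. If $a$ is the tuple of residues of a tree presentation with rational weights whose parabolic bundle is semistable, then $S_a\geq-C_m$.
\end{theorem}

We recall the required facts from Arakelov geometry in Section~\ref{subsec:arakelov}, and apply them to a ramified cover of $\bP^1$ in Section~\ref{subsec:cover}.

\subsection{The arithmetic Bogomolov inequality}\label{subsec:arakelov}

Let $\cY$ be a regular projective arithmetic surface over $\cO_K$ with geometrically connected generic fiber. A Hermitian bundle $\overline\cE=(\cE,h)$ has a smooth metric over each embedding of $K$ in $\bC$, compatibly with complex conjugation. Put
\[
\Theta(\overline\cE)\coloneqq\widehat{\deg}\,\widehat{\operatorname{ch}}_2(\overline\cE)=\widehat{\deg}\big(\tfrac12\hat c_1(\overline\cE)^2-\hat c_2(\overline\cE)\big).
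\]
It has the following properties~\cite{GS}.
\begin{enumerate}[(A1)]
\item For an exact sequence $0\to\cE'\to\cE\to\cE''\to0$ with arbitrary metrics, the number $\Theta(\overline{\cE'})+\Theta(\overline{\cE''})-\Theta(\overline\cE)$ is the integral over $\cY(\bC)$ of a Bott--Chern form. The construction of~\cite{BC} gives a form which depends locally on the sequence and its metrics. The integral vanishes if the sequence is isometrically and holomorphically split over $\cY(\bC)$.
\item For a smooth family of metrics $h_t$ with Chern curvatures $F_t$,
\[
\frac d{dt}\Theta(\cE,h_t)=-\frac12\int_{\cY(\bC)}\tr\Big(h_t^{-1}\dot h_t\,\frac{\sqrt{-1}}{2\pi}F_t\Big).
\]
\end{enumerate}

\begin{theorem}[\cite{Moriwaki}, see also~\cite{Soule}]\label{thm:bogomolov}
If $\cE$ has rank $n$ and is semistable on the geometric generic fiber, then for any Hermitian metric,
\[
\widehat{\deg}\Big(\hat c_2(\overline\cE)-\frac{n-1}{2n}\hat c_1(\overline\cE)^2\Big)\geq0.
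\]
\end{theorem}

Suppose that in addition $\cE$ has degree zero on the generic fiber. The Hodge index theorem of Faltings and Hriljac~\cite{Faltings,Hriljac} gives $\widehat{\deg}\,\hat c_1(\overline\cE)^2\leq0$. This holds for every metric, since replacing a flat metric on $\det\cE$ by another one subtracts a Dirichlet integral. Consequently,
\begin{equation}\label{eq:negative}
\Theta(\overline\cE)\leq\frac1{2n}\widehat{\deg}\,\hat c_1(\overline\cE)^2\leq0.
\end{equation}

\subsection{The height of a tree presentation}\label{subsec:cover}

Fix a presentation as in Theorem~\ref{thm:bound}, and a common denominator $q$ of its weights. Adjoin to $K(z)$ the $q$-th roots $f_i$ of $(z-z_i)/(z-z_1)$ for $2\leq i\leq2m$. This defines a geometrically connected cover of $\bP^1_K$ of degree $\delta\coloneqq q^{2m-1}$, which is Galois over $\bC$. Choose a regular projective model $\cY$ with a morphism $\varpi\colon\cY\to\bP^1_{\cO_K}$, as provided by~\cite{Lipman}.

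The divisors $\varpi^*z_i$ are disjoint, and $\varpi^*z_i-\varpi^*z_1=q\operatorname{div}f_i$. Hence $\varpi^*z_i=qD_i$ for disjoint effective Cartier divisors $D_i$. Give $L_i\coloneqq\cO(z_i)$ the metric for which the canonical section has norm $e^{\psi_i}$, and give $\cO(D_i)$ the $q$-th root of its pullback. The numbers $\kappa_i\coloneqq\widehat{\deg}\,\hat c_1(\overline{L_i})^2$ depend only on the choices in Section~\ref{subsec:conventions}.

For $J\subseteq\{1,\ldots,2m\}$ let $\cE_J$ be the bundle which equals $\cO_\cY^n$ away from $\bigcup_{i\in J}D_i$, and which equals
\[
\bigoplus_{l=1}^n\cO(q\lambda_{il}D_i)\,v_{il}
\]
near $D_i$ for $i\in J$. These descriptions agree on overlaps because $G_i\in\mathrm{GL}_n(\bZ)$. Equip $\cE_J$ with the pullback of the metric
\[
h_J\coloneqq\exp\Big(2\sum_{i\in J}\psi_ia_i\Big).
\]
Over $\bC$, the displayed sheaf depends only on the filtration $V_i^{\geq\bullet}$, so the $v_{il}$ may be replaced by an orthonormal eigenbasis of $a_i$. This shows that $h_J$ extends to a smooth metric on $\cE_J$. It is compatible with complex conjugation because the $a_i$ are real. We omit the subscript when $J=\{1,\ldots,2m\}$.

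\begin{lemma}\label{lem:semistable}
On the geometric generic fiber, $\cE$ is semistable of degree zero.
\end{lemma}

\begin{proof}
This is the usual passage from parabolic to equivariant bundles~\cite{Biswas}. The degree is $\delta\sum\lambda_{il}=0$. The maximal destabilizing subbundle is Galois invariant, so it is the saturation of the pullback of a subbundle $F$ of the parabolic bundle. A local frame adapted to both $F$ and the flag shows that this saturation has degree $\delta\pdeg F\leq0$.
\end{proof}

\begin{lemma}\label{lem:additive}
$\Theta(\overline\cE)=\sum_i\Theta(\overline\cE_{\{i\}})$.
\end{lemma}

\begin{proof}
Since $\Theta(\overline\cE_\emptyset)=0$, it suffices to prove that for distinct $i,j\notin J$,
\[
\Theta(\overline\cE_J)+\Theta(\overline\cE_{J\cup\{i,j\}})=\Theta(\overline\cE_{J\cup\{i\}})+\Theta(\overline\cE_{J\cup\{j\}}).
\]
At each marked point the weights are all non-negative or all non-positive. The four bundles can therefore be named $\cA\subseteq\cB,\cC\subseteq\cD$, where $\cB$ and $\cC$ are obtained from $\cA$ by modifications at $z_i$ and $z_j$, respectively, and $\cD$ is obtained by making both. There is an exact sequence
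\[
0\longrightarrow\cA\longrightarrow\cB\oplus\cC\longrightarrow\cD\longrightarrow0.
\]
Let $\eta(\cB,\cC)$ be its Bott--Chern form. We must show that its integral is zero.

Omitting one or both modifications gives three further sequences, with forms $\eta(\cB,\cA)$, $\eta(\cA,\cC)$, and $\eta(\cA,\cA)$. Their integrals vanish by (A1), since in each case the middle term is isometric to the sum of the outer terms. The supports of $\psi_i$ and $\psi_j$ are disjoint, so near each point of $\cY(\bC)$ one of the two modifications changes neither the bundle nor the metric. By locality,
\[
\eta(\cB,\cC)+\eta(\cA,\cA)=\eta(\cB,\cA)+\eta(\cA,\cC),
\]
and the claim follows.
\end{proof}

\begin{lemma}\label{lem:single}
$|\Theta(\overline\cE_{\{i\}})|\leq\delta n\big(\tfrac12|\kappa_i|+[K:\bQ]\big)$.
\end{lemma}

\begin{proof}
Order the columns $v_1,\ldots,v_n$ of $G_i$ so that their weights satisfy $\lambda_1\geq\cdots\geq\lambda_n$. Let $\ell_l$ be the distance from $v_l$ to the span of $v_1,\ldots,v_{l-1}$. The ordered columns define a filtration of $\cE_{\{i\}}$ by subbundles. Its graded pieces are the bundles $\cO(q\lambda_lD_i)$, with norms multiplied by $\ell_l$.

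The Gram--Schmidt basis consists of eigenvectors of $a_i$, so it splits the filtration isometrically and holomorphically over $\bC$. By (A1) and the projection formula,
\[
\Theta(\overline\cE_{\{i\}})=\delta\sum_{l=1}^n\Big(\tfrac12\kappa_i\lambda_l^2-[K:\bQ]\,\lambda_l\log\ell_l\Big).
\]
We have $|\lambda_l|\leq1$, $\prod_l\ell_l=|\det G_i|=1$, and $\max(\ell_l,1)\leq|v_l|$. Therefore
\[
\sum_l|\log\ell_l|=2\sum_l\max(\log\ell_l,0)\leq\sum_l\log|v_l|^2\leq\sum_l\big(|v_l|^2-1\big)\leq n-1,
\]
because the last sum counts the non-zero entries of $G_i-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Let $x\in\mathfrak p$ and $g_a\coloneqq\exp(\sum_i\psi_ia_i)$. Over the given embedding $K\subset\bC$, let $h_t$ be the pullback of $g_ae^{2tx}g_a$. Use the conjugate metric over the conjugate embedding, and keep $h$ over all the others. Since $x$ vanishes near the marked points and near infinity, these are smooth metrics on $\cE$, with $h_0=h$.

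The map $e^{tx}g_a$ identifies the Chern connection of $g_ae^{2tx}g_a$ with the unitary connection defined by $e^{tx}\cdot B_a$, and it identifies $h_t^{-1}\dot h_t$ with $2x$. Hence (A2) gives
\[
\Theta(\cE,h_1)=\Theta(\cE,h_0)-\frac{2\delta n}{\pi}S_a(x).
\]
The left-hand side is non-positive by Lemma~\ref{lem:semistable} and~\eqref{eq:negative}. Using Lemmas~\ref{lem:additive} and~\ref{lem:single}, we conclude that
\[
S_a(x)\geq\frac{\pi}{2\delta n}\Theta(\cE,h_0)\geq-\frac\pi2\sum_{i=1}^{2m}\Big(\tfrac12|\kappa_i|+[K:\bQ]\Big)\eqqcolon-C_m.\qedhere
\]
\end{proof}

\section{Passing to the hyperfinite limit}\label{sec:limit}

In this section we let the rank tend to infinity. We first show that residues of tree presentations generate an injective algebra in the limit, then prove Theorem~\ref{thm:main}, and finish with consequences and an example.

\subsection{Limits of trees}

Fix a free ultrafilter $\omega$ on the positive integers.

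\begin{proposition}\label{prop:injective}
For each $k$, let $a^{(k)}$ be the tuple of residues of a tree presentation of rank $n_k$. Let $a$ be the resulting tuple in the tracial ultraproduct $\prod_\omega M_{n_k}(\bC)$. Then the von Neumann algebra $\cN$ generated by $a$ has a trace-preserving embedding in $R$.
\end{proposition}

\begin{proof}
Given $s\geq1$, a tree with $n$ vertices has a set of at most $n/s$ vertices whose removal leaves components of size at most $s$. To find it, root the tree, repeatedly select a lowest vertex whose remaining subtree has more than $s$ vertices, and discard that subtree.

For a single presentation, let $Z_r$ be the union of such sets for $s=2^r,2^{r+1},\ldots$. Then $Z_{r+1}\subseteq Z_r$ and $|Z_r|\leq2^{1-r}n$. Partition $\{1,\ldots,n\}$ into the components of the complement of $Z_r$ and the singletons in $Z_r$. Let $\cD_r\subseteq M_n(\bC)$ be the corresponding algebra of block-diagonal matrices. Its blocks have size at most $2^r$, and $\cD_r\subseteq\cD_{r+1}$.

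Deleting the entries on edges which meet $Z_r$ replaces $G_i$ by an invertible matrix $\widetilde G_i\in\cD_r$, with $\operatorname{rk}(G_i-\widetilde G_i)\leq2|Z_r|$. Let $P_t$ be the orthogonal projection onto $V_i^{\geq t}$, and let $\widetilde P_t\in\cD_r$ be the projection onto the span of the corresponding columns of $\widetilde G_i$. Their ranges have equal dimension and intersect in codimension at most $2|Z_r|$. Thus $\|P_t-\widetilde P_t\|_2^2\leq4|Z_r|/n$. Since $a_i=-1+\int_{-1}^1P_t\,dt$, we obtain
\begin{equation}\label{eq:block}
\operatorname{dist}_{\|\cdot\|_2}(a_i,\cD_r)\leq4\sqrt{|Z_r|/n}\leq6\cdot2^{-r/2}.
\end{equation}

Carry this out for each $k$ and put $\cD_r^\omega\coloneqq\prod_\omega\cD_r^{(k)}$. This algebra satisfies the standard polynomial identity of degree $2^{r+1}$, so it is of type I and in particular injective. The weak closure $\cD$ of the increasing union of the $\cD_r^\omega$ is then injective as well. By~\eqref{eq:block} it contains $\cN$, which is injective because it is the range of a conditional expectation on $\cD$.

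Finally, $\cN$ has separable predual. By Connes' theorem~\cite{Connes} it is approximately finite-dimensional, and hence it has a trace-preserving embedding in $R$.
\end{proof}

\subsection{Exact solutions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every $\mathrm{II}_1$ factor contains $R$, which gives (2)$\implies$(3). The implication (3)$\implies$(4) is a special case. For (4)$\implies$(1), approximate $u_1,\ldots,u_{m-1}$ in joint moments by unitary matrices, and define the last matrix by the product relation.

Assume (1), and choose tuples $U^{(k)}$ of unitary matrices of size $n_k$, with product $1$, whose distributions converge to $(\nu_1,\ldots,\nu_m)$. Perturb the first $m-1\geq2$ matrices slightly, and adjust the last one. We may then assume that each tuple is irreducible, and that each matrix has simple spectrum not containing $1$.

By (P1) there is a stable parabolic bundle with the corresponding weights. By (P2) we can move these weights by less than $1/k$ to generic rational weights $\alpha^{(k)}$ for which a stable bundle still exists. Theorem~\ref{thm:tree} provides an $\alpha^{(k)}$-stable bundle with a tree presentation. Let $a^{(k)}$ be its residues, and let $a$ and $\cN$ be as in Proposition~\ref{prop:injective}. The unitary $\exp(2\pi\sqrt{-1}a_i)$ has distribution $\nu_i$ for $i\leq m$, and it equals $1$ for $i>m$.

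We claim that $S_a\geq-C_m$. Suppose first that $x=\sum_l\phi_lc_l$ is a finite sum, with real $\phi_l\in C_c^\infty(\Omega)$ and self-adjoint $c_l\in\cN$. Lift each $c_l$ to a bounded sequence of Hermitian matrices, which gives test functions $x^{(k)}$. The integrands defining $S_{a^{(k)}}(x^{(k)})$ are uniformly bounded and equicontinuous on a fixed compact subset of $[0,1]\times\Omega$. Their pointwise limit along $\omega$ is the integrand defining $S_a(x)$. By Theorem~\ref{thm:bound},
\[
S_a(x)=\lim_{k\to\omega}S_{a^{(k)}}(x^{(k)})\geq-C_m.
\]
Any $x\in\mathfrak p$ is a limit in the $C^2$ norm of such finite sums, with supports in a fixed compact set, and $S_a$ is continuous under these limits. This proves the claim.

Theorem~\ref{thm:flat} now gives unitaries $u_1,\ldots,u_{2m}\in\cN$ with product $1$. For $i\leq m$ the distribution of $u_i$ is $\nu_i$. For $i>m$ it is the point mass at $1$, so $u_i=1$ by faithfulness of the trace. Embedding $\cN$ in $R$ gives (2).
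\end{proof}

\subsection{Consequences}

\begin{corollary}
For any probability measures $\nu,\nu'$ on the circle, there are unitaries $u,u'\in R$ with these distributions such that the distribution of $uu'$ is the free multiplicative convolution $\nu\boxtimes\nu'$.
\end{corollary}

\begin{proof}
By asymptotic freeness~\cite{Voiculescu}, $R^\omega$ contains free unitaries with distributions $\nu$ and $\nu'$. Apply Theorem~\ref{thm:main} to them and the inverse of their product.
\end{proof}

When $\nu$ and $\nu'$ have no atoms, $u$ and $u'$ cannot themselves be free, since they would generate a free group factor inside $R$.

\begin{corollary}
Let $\Gamma=\langle\gamma_1,\ldots,\gamma_m\mid\gamma_1^{p_1},\ldots,\gamma_m^{p_m},\ \gamma_1\cdots\gamma_m\rangle$. For every unitary representation of $\Gamma$ in $R^\omega$ there is one in $R$ with the same traces on all powers of the $\gamma_i$.
\end{corollary}

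\begin{proof}
The relation $u^{p_i}=1$ depends only on the distribution of $u$.
\end{proof}

\begin{example}
One cannot replace $R$ in Theorem~\ref{thm:main} by a finite algebra of type I. Let $\lambda$ be a number of modulus one which is not a root of unity. The crossed product of the corresponding irrational rotation factor by the flip is injective. It contains unitaries $x,y,w$ with
\[
yx=\lambda xy,\qquad w^2=1,\qquad wxw=x^{-1},\qquad wyw=y^{-1}.
\]
Put $u_1\coloneqq w$, $u_2\coloneqq xw$, $u_3\coloneqq yw$, and $u_4\coloneqq(u_1u_2u_3)^{-1}$. Then $u_1^2=u_2^2=u_3^2=1$ and $u_4^2=\lambda^{-1}$, and any solution with the same distributions satisfies these relations. In $M_n(\bC)$, taking determinants would give $\lambda^n=1$. Every finite algebra of type I has a non-zero finite-dimensional representation, so this point of $\cQ_4$ is not realized in any such algebra.
\end{example}

\end{document}
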